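\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\Real}{\mathbb R}
\newcommand{\To}{\longrightarrow}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\bary}{bar}
\DeclareMathOperator{\md}{md}
\newcommand{\divv}{\operatorname{div}}

\begin{document}

\title[Contracting Hadamard Spaces onto Their Flats]
{On Contracting Hadamard Spaces\\ onto Their Flats}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
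In a symmetric space of dimension $n$ and rank $k$, moving toward a
regular point at infinity contracts $n-k$ directions and expands none.
We construct a substitute for this motion in every proper cocompact
${\rm CAT}(0)$ space: the identity is at bounded distance from a
$(1+\eps)$-Lipschitz average of maps into flats. As a consequence, in a
cocompact Hadamard manifold all minimal submanifolds of dimension above
the rank, minimizing or not, satisfy a uniform linear isoperimetric
inequality. We also show that in the fundamental group of a closed
nonpositively curved manifold, subgroups of small critical exponent have
homological dimension at most the rank.
\end{abstract}
\maketitle

\section{Introduction} \label{S:Introduction}
The large scale geometry of a nonpositively curved space is expected to
look negatively curved in dimensions above its rank. Here and below,
rank means the largest dimension of a flat. Gromov proposed several forms
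of this principle in~\cite[\S6.B$_2$]{Gromov}. Brady and
Farb~\cite{BradyFarb} introduced the filling invariants at infinity
$\divv_j$ and asked whether they detect the rank of a symmetric space.
Leuzinger~\cite{Leuzinger} and Hindawi~\cite{Hindawi} proved that they
do.

Hindawi's proof isolates the reason. In a symmetric space of dimension
$n$ and rank $k$, radial projection along regular directions contracts
$n-k$ directions exponentially, see~\cite[Lemma~4.1]{Hindawi}. If the
center of projection is a regular point at infinity, then this holds
everywhere. Moving all points a fixed large distance toward that center
is a $1$-Lipschitz map which nearly destroys all volumes of dimension
bigger than $k$.

A general Hadamard space has no regular directions, and the theory has
been extended by other means. Wenger proved that filling invariants at
infinity detect the rank of every proper cocompact Hadamard
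space~\cite{Wenger06}, and that fillings are sub-Euclidean from the rank
on~\cite{Wenger11}. Kleiner and Lang~\cite{KleinerLang} built a theory of
higher rank hyperbolicity on the second result. Gromov's conjecture that
these fillings are linear was proved under a finite Nagata dimension
hypothesis by Peteranderl~\cite{Peteranderl}, following work of Lang,
Stadler and Urech~\cite{LSU}, and very recently for all proper cocompact
Hadamard spaces in~\cite{Linear}. Stadler~\cite{Stadler} showed that it
fails without cocompactness.

A filling inequality says that each cycle has some efficient filling. In
particular it controls volume minimizing submanifolds. In a symmetric
space the contraction gives much more, and this suggests two questions.

\noindent{\bf Question~1.} Does the contraction itself exist in every
cocompact Hadamard space?

\noindent{\bf Question~2.} Do all minimal submanifolds of dimension above
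the rank behave as they do in negative curvature?

We answer both questions positively. Our main result is the following.

\begin{thm} \label{T:main}
Let $X$ be a proper cocompact Hadamard space and let $\eps>0$. There
exist a constant $D$, a map $g \colon X \To X$, countably many
$1$-Lipschitz maps $f_i \colon X \To F_i$ into flats $F_i \subset X$, and
weights $w_x(i) \geq 0$ with $\sum_i w_x(i)=1$, such that:
\begin{enumerate}[\upshape i.]
\item $d(x,g(x)) \leq D$ for all $x$, and $d(x,f_i(x)) \leq D$ whenever
$w_x(i)>0$.
\item If $d(x,y) \leq 1$, then
\begin{equation} \label{E:main}
d(g(x),g(y)) \leq \sum_i w_x(i)\, d(f_i(x),f_i(y)) + \eps\, d(x,y).
\end{equation}
\end{enumerate}
Moreover there is $\delta=\delta(X,\eps)>0$ such that $g$ can be chosen
to commute with any given discrete group of isometries of critical
exponent less than $\delta$.
\end{thm}

\begin{cor} \label{C:volume}
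Let $X$ be a proper cocompact Hadamard space of rank $k$. For every
$\eps>0$ there is a $(1+\eps)$-Lipschitz map $G \colon X \To X$, at
bounded distance from the identity, such that
\[
\vol_m(G \circ u) \leq \eps \vol_m(u)
\]
for every $m>k$ and every Lipschitz map $u$ from a finite
$m$-dimensional complex to $X$.
\end{cor}

Thus a single map contracts all volumes above the rank at once, at every
scale. Linear filling follows from this in a few lines, see
Remark~\ref{R:filling}.

On a manifold, inequality~\eqref{E:main} can be differentiated. The
result is a pointwise characterization of the rank, by a vector field
which plays the role of the gradient of a regular Busemann function.

\begin{thm} \label{T:manifolds}
Let $X$ be a cocompact Hadamard manifold of dimension $n$, and let
$0 \leq l<n$. The following are equivalent:
\begin{enumerate}[\upshape i.]
\item The rank of $X$ is at most $l$.
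\item For every $\eps>0$ there is a bounded smooth vector field $Z$ such
that, at every point, all eigenvalues of the quadratic form
$v \mapsto \langle \nabla_v Z,v\rangle$ are at least $-\eps$, and at
least $n-l$ of them are at least~$1$.
\item There is a constant $C$ such that every compact immersed
submanifold $N$ of dimension $m>l$, with mean curvature vector
$\mathbf H$, satisfies
\begin{equation} \label{E:linear}
\vol_m(N) \leq C \Big( \vol_{m-1}(\partial N)
 + \int_N \abs{\mathbf H} \Big).
\end{equation}
\item Every complete minimal immersed submanifold of dimension bigger
than $l$ has at least exponential volume growth.
\end{enumerate}
\end{thm}

In particular, above the rank the Cheeger constant and the bottom of the
spectrum of a complete minimal submanifold are bounded below by positive
constants which depend only on $X$. No stability, properness or curvature
bound is required of the submanifold. Inequality~\eqref{E:linear} is
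classical when $K \leq -a^2<0$, by the argument of Yau~\cite{Yau}, and
the same argument applies to a regular Busemann function on a symmetric
space. See Fraczyk and Lowe~\cite{FraczykLowe} for much finer growth
estimates in symmetric spaces. In a general Hadamard manifold one has the
inequality of Hoffman and Spruck~\cite{HoffmanSpruck}, whose left side is
$\vol_m(N)^{(m-1)/m}$.

The equivariant part of Theorem~\ref{T:main} gives a gap theorem for
subgroups.

\begin{thm} \label{T:exponent}
Let $M$ be a closed Riemannian manifold of nonpositive curvature whose
universal cover has rank $k$. There is $\delta>0$ such that every
subgroup $\Gamma<\pi_1(M)$ of critical exponent less than $\delta$
satisfies $H_m(\Gamma;A)=0$ for all $m>k$ and all $\Gamma$-modules $A$.
\end{thm}

The bound $k$ is attained by any subgroup isomorphic to $\mathbb Z^k$.
Bounds on homological dimension in terms of the critical exponent were
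obtained for Kleinian groups by Kapovich~\cite{Kapovich}, and more
generally by Connell, McReynolds and Wang~\cite{CMW}. They rest on lower
bounds for Hessians of Busemann functions, which are not available here.

The proof of Theorem~\ref{T:main} alternates two operations. A long
radial motion carries each bounded set close to a convex set with one
more Euclidean factor. A slowly varying partition of unity then lets us
continue separately in each of these convex sets. The induction on the
Euclidean factor is modelled on the theorem of Adams and
Ballmann~\cite{AdamsBallmann} on amenable groups of isometries. The
partitions are those of Yu's property~A~\cite{Yu}. The closest earlier
work is~\cite{Linear}, which names radial shortening, metric
sparsification and property~A among its keywords. We have not seen its
proof and we claim no novelty for these ingredients. No result
of~\cite{Linear} is used below.

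Section~\ref{S:Definitions} fixes the notation and lists the standard
facts we need. The partitions of unity are constructed in
section~\ref{S:Partitions}, and the radial motion is studied in
section~\ref{S:Radial}. Theorem~\ref{T:main} and
Corollary~\ref{C:volume} are proved in section~\ref{S:Contraction},
Theorem~\ref{T:manifolds} in section~\ref{S:Minimal}, and
Theorem~\ref{T:exponent} in section~\ref{S:Exponent}.

\section{Definitions and Background} \label{S:Definitions}
A Hadamard space is a complete ${\rm CAT}(0)$ space. Our general
reference is~\cite{BH}. Throughout, $X$ is a proper Hadamard space which
is cocompact, meaning that the translates of some compact set under the
isometry group cover $X$. The group need not be discrete. We write
$B_r(x)$ for the closed ball. A $j$-flat is a subset isometric to
$\Real^j$, and a $j$-orthant is a subset isometric to
$Q^j=[0,\infty)^j$. For $j=0$ both are points. The number of points of a
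$1$-separated set in a ball is bounded in terms of the radius. In
particular the rank $k$ of $X$ is finite.

The critical exponent of a discrete group $\Gamma$ of isometries is the
infimum of the numbers $s>0$ for which
$\sum_{\gamma \in \Gamma} e^{-s\,d(o,\gamma o)}$ converges. It does not
depend on $o \in X$.

The nearest point projection to a closed convex set is $1$-Lipschitz. In
any Hadamard space, the union of all lines at bounded distance from a
given line is a closed convex set, which splits isometrically as
$\Real \times Y'$. See~\cite[II.2.4, II.2.14]{BH}. Reshetnyak's
quadruple comparison, see~\cite[\S2]{Sturm}, gives for any four points
\begin{equation} \label{E:quadruple}
\abs{d(x,p)^2-d(x,q)^2-d(y,p)^2+d(y,q)^2} \leq 2\,d(x,y)\,d(p,q).
\end{equation}

All measures below are countable convex combinations of Dirac measures
$\delta_z$, with bounded support. The distance $W(\mu,\nu)$ is the
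infimum of $\int d(z,z')$ over all couplings of $\mu$ and $\nu$. For
probability vectors $\alpha$ and $\beta$ we have
\begin{equation} \label{E:W1}
W\Big(\sum \alpha_q\mu_q,\sum \alpha_q\nu_q\Big)
 \leq \sum \alpha_q W(\mu_q,\nu_q),
\end{equation}
and, if all $\nu_q$ with $\alpha_q+\beta_q>0$ are supported in one ball
of radius $r$,
\begin{equation} \label{E:W2}
W\Big(\sum \alpha_q\nu_q,\sum \beta_q\nu_q\Big)
 \leq r\norm{\alpha-\beta}_1.
\end{equation}
For the first inequality, add up couplings. For the second, leave the
common part in place and move the remaining mass
$\frac12\norm{\alpha-\beta}_1$ by at most $2r$. The barycenter
$\bary(\mu)$ is the point which minimizes
$z \mapsto \int d(z,\cdot)^2\,d\mu$. It commutes with isometries, and
by~\cite[Theorem~6.3]{Sturm}
\begin{equation} \label{E:barycenter}
d(\bary(\mu),\bary(\nu)) \leq W(\mu,\nu).
\end{equation}

Let $u$ be a Lipschitz map from an open subset of $\Real^m$ to $X$. By
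Kirchheim's theorem~\cite{Kirchheim}, for almost every $t$ there is a
seminorm $\md_t u$ with
\[
d(u(t+v),u(t+v'))=\md_t u(v-v')+o(\abs v+\abs{v'}).
\]
In a Hadamard space the sum of the squared diagonals of a quadrilateral
is at most the sum of its squared sides. The seminorm inherits this
property, so it satisfies the parallelogram law, and its square is a
quadratic form. The Jacobian of $u$ at $t$ is the square root of the
determinant of this form, and $\vol_m(u)$ is the integral of the
Jacobian. For a map defined on an $m$-dimensional complex we add over the
$m$-simplices. When $X$ is a manifold this is the usual volume, counted
with multiplicity.

\section{Slowly Varying Partitions of Unity} \label{S:Partitions}
The next proposition is a form of property~A. We include a proof in order
to keep the paper self-contained. We run a random walk from a base point
toward $x$ and stop it near $x$. A step taken at distance $t$ from $x$
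depends on $x$ with Lipschitz constant $O(1/t)$, and only the squares of
these constants add up.

\begin{prop} \label{P:partition}
For every $\eta>0$ there exist $R>0$, a countable set
$\Lambda \subset X$, and probability vectors
$\varphi(x)=(\varphi_q(x))_{q \in \Lambda}$, $x \in X$, such that
$\varphi_q(x)=0$ when $d(x,q)>R$, and
\[
\norm{\varphi(x)-\varphi(y)}_1 \leq \eta\, d(x,y)
\quad\text{for all } x,y \in X.
\]
\end{prop}
\begin{proof}
Let $\Lambda$ be a maximal $1$-separated set, and let $N$ bound the
number of its points in a ball of radius $4$. Fix $L \geq 5$. For
$p \in \Lambda$ and $q \in \Lambda \cap B_4(p)$ put
\[
a_x(p,q)=\max\{d(x,p)-d(x,q)-1,\ 0\}.
\]
We regard $a_x(p)$ as a Euclidean vector with at most $N$ coordinates. If
$d(x,p) \geq 3$, some $q \in \Lambda$ lies within distance $1$ of the
point of $\overline{px}$ at distance $3$ from $p$. Hence
$\abs{a_x(p)} \geq 1$.

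Write $u_x=d(x,p)-d(x,q)$ and $s_x=d(x,p)+d(x,q)$.
By~\eqref{E:quadruple}, $\abs{u_xs_x-u_ys_y} \leq 8\,d(x,y)$. Since
$\abs{u_y} \leq 4$ and $\abs{s_x-s_y} \leq 2\,d(x,y)$, we get
$s_x\abs{u_x-u_y} \leq 16\,d(x,y)$. Therefore
\begin{equation} \label{E:a}
\abs{a_x(p)-a_y(p)} \leq 16\sqrt N\, \frac{d(x,y)}{d(x,p)}.
\end{equation}

Let $\theta(t)$ equal $\pi/2$ for $t \leq L$, equal $0$ for $t \geq 2L$,
and be affine in between. With $\theta=\theta(d(x,p))$, define the unit
vector
\[
v_x(p)=\Big(\sin\theta,\ \cos\theta\,\frac{a_x(p)}{\abs{a_x(p)}}\Big),
\]
which is understood to be $(1,0)$ when $d(x,p) \leq L$. The $x$-walk is
the following Markov chain on $\Lambda$. At $p$, the square of the first
coordinate of $v_x(p)$ is the probability of stopping, and the square of
the coordinate $v_x(p,q)$ is the probability of moving to $q$. Each move
decreases the distance to $x$ by more than $1$. So the walk stops after
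boundedly many moves, at a point of $B_{2L}(x)$. Fix $p_0 \in \Lambda$,
and let $\varphi(x)$ be the law of the final point of the $x$-walk
started at $p_0$. Take $R=2L$.

Suppose that $d(x,y) \leq 1$, and put
$e(p)=\frac12\abs{v_x(p)-v_y(p)}^2$. If $d(x,p) \leq L-1$, then $e(p)=0$.
Otherwise both $x$ and $y$ are at distance at least $3$ from $p$. The two
values of $\theta$ differ by at most $\pi\, d(x,y)/(2L)$, and they agree
if $d(x,p) \geq 3L$. Together with~\eqref{E:a} this gives
\begin{equation} \label{E:e}
e(p) \leq \frac{c^2\, d(x,y)^2}{2\, d(x,p)^2},
\qquad c=5+32\sqrt N.
\end{equation}

Let $P_x^p$ be the law of the whole trajectory of the $x$-walk started at
$p$, and put $A(p)=\sum_\omega (P_x^p(\omega)P_y^p(\omega))^{1/2}$.
Conditioning on the first step and using
$\langle v_x(p),v_y(p)\rangle=1-e(p)$, we find
\[
1-A(p)=e(p)+\sum_q v_x(p,q)\,v_y(p,q)\,(1-A(q)).
\]
The coefficients on the right are nonnegative and their sum is at most
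$1$. By induction, $1-A(p_0)$ is at most the largest sum of the numbers
$e(p)$ along a trajectory of the $x$-walk. So by~\eqref{E:e},
\[
1-A(p_0) \leq \frac{c^2 d(x,y)^2}{2}\sum_{i \geq 0}\frac1{(L-1+i)^2}
 \leq \frac{c^2 d(x,y)^2}{2(L-2)}.
\]
The Cauchy--Schwarz inequality now gives
\[
\norm{\varphi(x)-\varphi(y)}_1 \leq \norm{P_x^{p_0}-P_y^{p_0}}_1
 \leq 2\sqrt{2(1-A(p_0))} \leq \frac{2c}{\sqrt{L-2}}\, d(x,y).
\]
Subdividing geodesics removes the restriction $d(x,y) \leq 1$. It remains
to take $L$ large.
\end{proof}

\section{Radial Motion in Convex Products} \label{S:Radial}
In this section we consider families of nonempty closed convex subsets of
$X$. Let $\mathscr F$ be the family of flats and $\mathscr O$ the family
of orthants, in both cases of all dimensions. Let $\mathscr P_j$ be the
family of closed convex subsets which split isometrically as
$Q^j \times Y$. The factor $Y$ may be bounded. Note that
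$X \in \mathscr P_0$.

\begin{defn} \label{D:moves}
A family $\mathscr C$ \emph{moves into} a family $\mathscr C'$ if for
every $R$ there is $T$ with the following property. Each
$C \in \mathscr C$ admits a $1$-Lipschitz map $\Phi \colon C \To X$ which
moves no point by more than $T$, and which sends every subset of diameter
at most $R$ into the $1$-neighborhood of some member of $\mathscr C'$.
\end{defn}

The member of $\mathscr C'$ depends on the subset, but the map $\Phi$
does not.

\begin{lem} \label{L:orthants}
Every orthant has dimension at most $k$, so that $\mathscr P_{k+1}$ is
empty. The family $\mathscr O$ moves into $\mathscr F$.
\end{lem}
\begin{proof}
Consider isometric embeddings in $X$ of $j$-dimensional Euclidean balls
whose radii tend to infinity. After composing with isometries of $X$, we
may assume that the centers stay in a compact set. A subsequence then
converges, uniformly on bounded sets, to an isometric embedding of
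$\Real^j$. This proves the first statement. Arguing by contradiction, it
also shows that for every $R$ there is $t \geq R$ such that, in any
isometrically embedded Euclidean ball of radius $t$ and dimension at most
$k$, the concentric ball of radius $R$ lies in the $1$-neighborhood of a
flat. On an orthant let $\Phi$ be the translation by $(t,\dots,t)$, and
take $T=t\sqrt k$.
\end{proof}

\begin{lem} \label{L:products}
For $0 \leq j \leq k$, the family $\mathscr P_j$ moves into
$\mathscr P_{j+1} \cup \mathscr O$.
\end{lem}
\begin{proof}
Let $C=Q^j \times Y$ and choose $o \in Y$. For $t \geq 0$ let
$\rho^t \colon Y \To Y$ move each point $y$ toward $o$ by the distance
$\min\{t,d(y,o)\}$. In the Euclidean plane with origin $o$, this map is
the identity minus the projection to a disk, and it is $1$-Lipschitz. By
triangle comparison $\rho^t$ is $1$-Lipschitz on $Y$. We claim that
$\Phi=\mathrm{id}\times\rho^T$ has the required property once $T$ is
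large in terms of $R$.

Suppose not. Then for each positive integer $n$ there are
$C_n=Q^j \times Y_n$, $o_n \in Y_n$, and a nonempty set $S_n \subset C_n$
of diameter at most $R$, such that
$S_n'=(\mathrm{id}\times\rho^n)(S_n)$ is not contained in the
$1$-neighborhood of any member of $\mathscr P_{j+1}\cup\mathscr O$.
Replacing $Q^j$ by a translate contained in it, we may assume that
\[
S_n \subset [0,R]^j \times E_n,
\]
where $E_n \subset Y_n$ is compact and has diameter at most $R$. Identify
$Y_n$ with $\{0\}\times Y_n \subset X$, and choose $y_n \in E_n$.

By cocompactness we may assume that the points $\rho^n(y_n)$ stay in a
compact set. Pass to a subsequence such that the sets $Y_n$ converge, in
the pointed Hausdorff sense, to a closed convex set $Y \subset X$, the
embeddings $Q^j\times Y_n \To X$ converge to an isometric embedding
$Q^j \times Y \To X$, and the sets $\rho^n(E_n)$ converge to a compact
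set $E \subset Y$. For large $n$ the set $S_n'$ lies in the
$1$-neighborhood of $Q^j \times E$. We may also assume that
$d(y_n,o_n)-n$ has a limit $\ell \in [-\infty,\infty]$.

If $\ell=-\infty$, then $\rho^n(E_n)=\{o_n\}$ for large $n$. So $S_n'$
lies in an orthant, which is a contradiction.

If $\ell$ is finite, we may assume that $o_n$ converges to a point $o$,
and that the segments $\overline{o_ny_n}$ converge to a ray in $Y$
starting at $o$. For any $y_n' \in E_n$ the segments
$\overline{o_ny_n'}$ converge to the same ray, because their lengths tend
to infinity and $d(y_n,y_n') \leq R$. Hence $E$ lies on this ray, and
$Q^j \times E$ lies in a $(j+1)$-orthant. This is again a contradiction.

If $\ell=\infty$, we may assume that the paths
$t \mapsto \rho^{n+t}(y_n)$, $t \geq -n$, converge to a complete line $c$
in $Y$. Given $z \in E$, choose $y_n' \in E_n$ with $\rho^n(y_n') \to z$.
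The corresponding paths subconverge to a line through $z$. This line
stays within distance $R$ of $c$, since the maps $\rho^{n+t}$ are
$1$-Lipschitz. So $E$ lies in the parallel set $\Real \times Y'$ of $c$
in $Y$. Being bounded, $E$ lies in $[t_0,\infty)\times Y'$ for some
$t_0$. Thus $Q^j \times E$ lies in a member of $\mathscr P_{j+1}$, and
this last contradiction proves the lemma.
\end{proof}

\section{Construction of the Contraction} \label{S:Contraction}
We now patch the maps of section~\ref{S:Radial} together. The following
definition records what is preserved by the induction.

\begin{defn} \label{D:decomposition}
An \emph{$(\eps,D)$-decomposition} of a closed convex set $C \subset X$
consists of countably many $1$-Lipschitz maps $f_i \colon C \To F_i$ into
flats of $X$, and probability vectors $w_x=(w_x(i))_i$, $x \in C$, such
that the measures
\[
\mu_{x,y}=\sum_i w_x(i)\,\delta_{f_i(y)}
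\]
satisfy:
\begin{enumerate}[\upshape (a)]
\item $\mu_{x,x}$ is supported in $B_D(x)$ for every $x \in C$.
\item $W(\mu_{x,y},\mu_{y,y}) \leq \eps\, d(x,y)$ whenever
$d(x,y) \leq 1$.
\end{enumerate}
A family is \emph{decomposable} if for every $\eps>0$ there is $D$ such
that each of its members has an $(\eps,D)$-decomposition.
\end{defn}

In $\mu_{x,y}$ the first point determines the weights and the second is
the point being mapped. Condition~(b) says that changing the weights
alone costs little.

\begin{lem} \label{L:induction}
If $\mathscr C$ moves into a decomposable family $\mathscr C'$, then
$\mathscr C$ is decomposable.
\end{lem}
\begin{proof}
Let $\eps>0$. The constants are chosen in the following order. First
choose $D'$ such that every member of $\mathscr C'$ has an
$(\eps/2,D')$-decomposition. Next let $\varphi$ and $R$ be given by
Proposition~\ref{P:partition} for
\[
\eta=\frac{\eps}{2(1+D')}.
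\]
Finally let $T$ be given by Definition~\ref{D:moves} for sets of diameter
at most $2R+2$.

Let $C \in \mathscr C$, with its map $\Phi$. For each $q \in \Lambda$
such that $S_q=C \cap B_{R+1}(q)$ is nonempty, choose
$C_q \in \mathscr C'$ whose $1$-neighborhood contains $\Phi(S_q)$. Let
$\psi_q \colon C \To C_q$ be $\Phi$ followed by the nearest point
projection. This map is $1$-Lipschitz, and
\begin{equation} \label{E:psi}
d(\psi_q(x),\Phi(x)) \leq 1 \quad\text{for } x \in S_q.
\end{equation}
Choose an $(\eps/2,D')$-decomposition $(f^q_i,w^q)$ of $C_q$, with
measures $\mu^q$. Define
\[
f_{q,i}=f_i^q \circ \psi_q, \qquad
w_x(q,i)=\varphi_q(x)\,w^q_{\psi_q(x)}(i).
\]
The maps $f_{q,i}$ are $1$-Lipschitz maps into flats, and the associated
measures are
\[
\mu_{x,y}=\sum_q \varphi_q(x)\,\mu^q_{\psi_q(x),\psi_q(y)}.
\]
If $\varphi_q(x)>0$ then $x \in S_q$. So~\eqref{E:psi} shows that (a)
holds with $D=T+1+D'$.

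To prove (b), let $d(x,y) \leq 1$ and put
$\nu_q=\mu^q_{\psi_q(y),\psi_q(y)}$. By~\eqref{E:W1} and condition~(b)
for the sets $C_q$,
\[
W\Big(\mu_{x,y},\sum_q\varphi_q(x)\nu_q\Big) \leq \frac\eps2\,d(x,y).
\]
If $\varphi_q(x)+\varphi_q(y)>0$, then $y \in S_q$. By~\eqref{E:psi}, all
the corresponding measures $\nu_q$ are supported in the one ball
$B_{1+D'}(\Phi(y))$. So by~\eqref{E:W2},
\[
W\Big(\sum_q\varphi_q(x)\nu_q,\ \mu_{y,y}\Big)
 \leq (1+D')\,\eta\, d(x,y)=\frac\eps2\,d(x,y).
\]
Adding the two estimates gives (b).
\end{proof}

\begin{rem}
The displacement $T$ may be enormous compared with $1/\eta$. It does not
enter the last estimate, because the same map $\Phi$ is used for every
$q$. This is why the choice of constants is not circular.
\end{rem}

\begin{proof}[Proof of Theorem~\ref{T:main}]
The identity map of a flat is a $(0,0)$-decomposition of it, so
$\mathscr F$ is decomposable. By Lemma~\ref{L:orthants} and
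Lemma~\ref{L:induction}, so is $\mathscr O$. The family
$\mathscr P_{k+1}$ is empty, and a union of two decomposable families is
decomposable. By Lemma~\ref{L:products}, Lemma~\ref{L:induction} and
downward induction on $j$, each $\mathscr P_j$ is decomposable. In
particular $X$ has an $(\eps,D)$-decomposition for some $D$.

Define $g(x)=\bary(\mu_{x,x})$. By~\eqref{E:barycenter} and (a),
$d(x,g(x)) \leq W(\delta_x,\mu_{x,x}) \leq D$, and statement~i follows.
If $d(x,y) \leq 1$, then
\begin{align*}
d(g(x),g(y)) &\leq W(\mu_{x,x},\mu_{x,y})+W(\mu_{x,y},\mu_{y,y})\\
 &\leq \sum_i w_x(i)\,d(f_i(x),f_i(y))+\eps\,d(x,y),
\end{align*}
which is statement~ii.

For the last statement we average against a Poincar\'e series, as in the
construction of natural maps~\cite{BCG}. Start with an
$(\eps/2,D)$-decomposition of $X$, where $D \geq 1$, and put
$\delta=\eps/(4D)$. Let $\Gamma$ have critical exponent less than
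$\delta$. Fix $o \in X$ and set
\[
p_\gamma(x)=\frac{e^{-\delta\, d(x,\gamma o)}}
 {\sum_{\gamma' \in \Gamma} e^{-\delta\, d(x,\gamma' o)}}.
\]
Each function $\log p_\gamma$ is $2\delta$-Lipschitz. So
$\norm{p(x)-p(y)}_1 \leq e^{2\delta d(x,y)}-1$, and subdividing the
segment $\overline{xy}$ improves this bound to $2\delta\, d(x,y)$.
Consider the maps $\gamma f_i\gamma^{-1}$ with the weights
$p_\gamma(x)\,w_{\gamma^{-1}x}(i)$. Their measures are
\[
\tilde\mu_{x,y}=\sum_{\gamma}p_\gamma(x)\,
 \gamma_*\mu_{\gamma^{-1}x,\gamma^{-1}y}.
\]
Condition (a) holds with the same $D$. By~\eqref{E:W1}
and~\eqref{E:W2}, condition (b) holds with the constant
$\eps/2+2\delta D=\eps$. Since
$\tilde\mu_{\gamma x,\gamma x}=\gamma_*\tilde\mu_{x,x}$, the map
$g(x)=\bary(\tilde\mu_{x,x})$ commutes with $\Gamma$.
\end{proof}

We turn to volumes.

\begin{lem} \label{L:volume}
A map $g$ satisfying~\eqref{E:main} is $(1+\eps)$-Lipschitz. If $u$ is a
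Lipschitz map from a finite $m$-dimensional complex to $X$ and $m>k$,
then
\[
\vol_m(g\circ u) \leq \big(\sqrt{k/m}+\eps\big)^m \vol_m(u).
\]
\end{lem}
\begin{proof}
The first statement holds for nearby points by~\eqref{E:main}, and hence
for all points. For the second, work on one simplex. At almost every
point $t$, the maps $u$ and $g \circ u$ have metric differentials and the
countably many maps $f_i \circ u$ are differentiable. Let $L_i$ be the
differential of $f_i \circ u$ at $t$. It has rank at most $k$, and
$\abs{L_iv} \leq \md_t u(v)$. By~\eqref{E:main} and dominated
convergence,
\[
\md_t(g\circ u)(v) \leq \sum_i w_{u(t)}(i)\abs{L_iv}+\eps \md_t u(v).
\]
If $\md_t u$ is degenerate then so is $\md_t(g \circ u)$. Otherwise let
$e_1,\dots,e_m$ be orthonormal for $\md_t u$. With respect to this norm
$L_i$ has at most $k$ nonzero singular values, each at most $1$. So
$\sum_a\abs{L_ie_a}^2 \leq k$, and therefore
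\begin{equation} \label{E:trace}
\sum_{a=1}^m \md_t(g \circ u)(e_a) \leq \sqrt{km}+m\eps.
\end{equation}
By Hadamard's inequality, the ratio of the two Jacobians is at most the
product of the $m$ terms on the left. The inequality of arithmetic and
geometric means completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:volume}]
Fix $\eps_0>0$ such that
\begin{equation} \label{E:lambda}
\lambda=\sqrt{k/(k+1)}+\eps_0<1.
\end{equation}
Choose $N$ with $\lambda^N \leq \eps$, and then $0<\eta \leq \eps_0$ with
$(1+\eta)^N \leq 1+\eps$. Let $g$ be given by Theorem~\ref{T:main} with
$\eta$ in place of $\eps$. By Lemma~\ref{L:volume}, the iterate $G=g^N$
has the required properties.
\end{proof}

\begin{rem} \label{R:filling}
Here is how linear filling, proved for integral cycles in~\cite{Linear},
follows for the spheres and balls used by Brady and Farb. Let $G$ be
given by Corollary~\ref{C:volume} for $\eps=1/2$, and let $D$ bound its
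displacement. Let $f \colon S^m \To X$ be Lipschitz with
$m \geq \max\{k,1\}$, and let $V<\infty$ be the infimum of the volumes of
its Lipschitz fillings. By convexity of the distance, the geodesic
homotopy from $f$ to $G \circ f$ has volume at most
$D(3/2)^m\vol_m(f)$. If $\hat f$ fills $f$, then this homotopy together
with $G\circ\hat f$ is another filling. Hence
$V \leq D(3/2)^m\vol_m(f)+V/2$, that is, $V \leq 2D(3/2)^m\vol_m(f)$.
\end{rem}

\section{Minimal Submanifolds of Hadamard Manifolds} \label{S:Minimal}
In this section $X$ is a manifold. The vector field in
Theorem~\ref{T:manifolds} will point from $g(x)$ toward $x$. Nonpositive
curvature converts contraction by $g$ into expansion by this field, with
no loss depending on the displacement of $g$.

\begin{lem} \label{L:Jacobi}
Let $g \colon X \To X$ be differentiable at $x$, and define
$Z_0(y)=-\exp_y^{-1}(g(y))$. For every unit vector $v \in T_xX$,
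\[
\langle \nabla_vZ_0,v\rangle \geq 1-\abs{D_xg(v)}.
\]
\end{lem}
\begin{proof}
Vary the geodesic $t \mapsto \exp_x(-tZ_0(x))$, $0 \leq t \leq 1$, by
moving $x$ in the direction $v$. The resulting Jacobi field satisfies
$J(0)=v$, $J'(0)=-\nabla_vZ_0$ and $J(1)=D_xg(v)$. In nonpositive
curvature $\abs{J}$ is convex, so
$\abs{J(1)} \geq 1+\langle J'(0),v\rangle$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:manifolds}]
Assume i. Let $\eta>0$ be small, and apply Theorem~\ref{T:main} with
$\eta$ in place of $\eps$. The field $Z_0$ of Lemma~\ref{L:Jacobi} is
locally Lipschitz and $\abs{Z_0} \leq D$. At almost every point, $g$ and
all the maps $f_i$ are differentiable, and the differentials of the $f_i$
have rank at most $l$. As in~\eqref{E:trace}, any orthonormal vectors
$e_0,\dots,e_l$ at such a point satisfy
\[
\sum_{a=0}^l \abs{Dg(e_a)} \leq \sqrt{l(l+1)}+(l+1)\eta
 \leq l+\tfrac12+(l+1)\eta.
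\]
Also $\norm{Dg} \leq 1+\eta$. By Lemma~\ref{L:Jacobi} we have, almost
everywhere and for all unit vectors $v$ and orthonormal vectors $e_a$,
\begin{equation} \label{E:field}
\langle\nabla_vZ_0,v\rangle \geq -\eta, \qquad
\sum_{a=0}^l\langle\nabla_{e_a}Z_0,e_a\rangle \geq \tfrac12-(l+1)\eta.
\end{equation}

Next we smooth $Z_0$. Take a locally finite smooth partition of unity
$\chi_\alpha$ with compact supports in coordinate charts. In a chart, the
left sides of~\eqref{E:field} are linear in $Z_0$ and its first
derivatives, which are locally bounded, and the coefficients are
continuous. So a sufficiently fine mollification $Z^\alpha$
satisfies~\eqref{E:field} on the support of $\chi_\alpha$ up to an
arbitrarily small error, and is arbitrarily close to $Z_0$ there. Put
$Z_1=\sum\chi_\alpha Z^\alpha$. Then
\[
\nabla Z_1=\sum\chi_\alpha\nabla Z^\alpha
 +\sum d\chi_\alpha\otimes(Z^\alpha-Z_0).
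\]
Hence we can arrange that $\abs{Z_1} \leq D+1$ and that $Z_1$ satisfies
both inequalities in~\eqref{E:field} everywhere, with their right sides
decreased by $\eta$.

Let $Z=4(l+1)Z_1$, and suppose that $(l+2)\eta \leq 1/4$ and
$8(l+1)\eta \leq \eps$. Then all eigenvalues of
$\langle\nabla_vZ,v\rangle$ are at least $-\eps$, and the sum of the
$l+1$ smallest is at least $l+1$. So at most $l$ eigenvalues are less
than $1$. This proves~ii.

Assume ii, and take the field $Z$ for $\eps=1/(2l+2)$. If $m>l$, the
trace of $\langle\nabla_vZ,v\rangle$ on any $m$-plane is at least the sum
of the $m$ smallest eigenvalues, and so at least $1/2$. Let $N$ be a
compact immersed $m$-manifold, with outward conormal $\nu$ along its
boundary. The first variation formula gives
\[
\tfrac12\vol_m(N) \leq \int_N \divv_N Z
 =\int_{\partial N}\langle Z,\nu\rangle-\int_N\langle Z,\mathbf H\rangle.
\]
This proves iii, with $C=2\sup\abs Z$.

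Assume iii, and let $N$ be complete and minimal, of dimension $m>l$.
Applying~\eqref{E:linear} to compact smooth domains in $N$ and using the
coarea formula, we get $\int_N\abs h \leq C\int_N\abs{\nabla h}$ for all
smooth compactly supported functions $h$. By approximation the same holds
for Lipschitz ones. Let $V(r)$ be the volume of the intrinsic ball of
radius $r$ about a point of $N$. Let $h$ equal $1$ on this ball and
decrease linearly to $0$ at radius $r+1$. Then
$V(r) \leq C\,(V(r+1)-V(r))$, which proves~iv.

Finally, a flat is a complete minimal submanifold of polynomial growth.
So iv implies~i.
\end{proof}

\begin{rem}
The proof of iii uses nothing about $N$ except the first variation
formula. So the mass of any compactly supported varifold of dimension
above the rank is at most $C$ times the total mass of its first
variation. For a complete minimal submanifold of such a dimension, iii
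bounds the Cheeger constant below by $1/C$. Cheeger's inequality then
bounds the bottom of the spectrum below by $1/(4C^2)$.
\end{rem}

\section{Subgroups of Small Critical Exponent} \label{S:Exponent}
We use the deformation argument of Federer and Fleming in the following
form. Fix a smooth triangulation of the closed manifold $M$ and an
integer $m \geq 1$. There is $v_0>0$ such that, for every covering space
$M'$ of $M$ with the lifted triangulation, every Lipschitz map of a
finite $m$-complex to $M'$ of $m$-volume less than $v_0$ is homotopic to
a map into the $(m-1)$-skeleton. Indeed, radial projections from suitable
interior points of simplices push the map into the $m$-skeleton and
multiply its volume by a constant which depends only on the triangulated
manifold $M$. See the proof of~\cite[Theorem~10.3.3]{Epstein}, or
\cite[Lemma~3.1]{Hindawi}. If $v_0$ is small, the new map misses an
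interior point of each $m$-simplex, and one more projection can be made.

\begin{proof}[Proof of Theorem~\ref{T:exponent}]
Let $X$ be the universal cover of $M$. Let $\eps_0$ and $\lambda<1$ be as
in~\eqref{E:lambda}, and let $\delta=\delta(X,\eps_0)$ be given by
Theorem~\ref{T:main}. Suppose that $\Gamma<\pi_1(M)$ has critical
exponent less than $\delta$. The equivariant map $g$ descends to a
Lipschitz self-map $\bar g$ of $M'=X/\Gamma$. The geodesic homotopy from
the identity to $g$ is also equivariant, so $\bar g$ is homotopic to the
identity. The estimate in Lemma~\ref{L:volume} is local, so $\bar g$
multiplies $m$-volumes by at most $\lambda$ for every $m>k$.

The manifold $M'$ is a $K(\Gamma,1)$. A class in
$H_m(\Gamma;A)=H_m(M';A)$ is carried by a finite subcomplex $K$ of
dimension at most $m$. If $m>k$, the volume of $\bar g^N|_K$ is less than
$v_0$ for large $N$. So the inclusion of $K$ is homotopic to a map into
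the $(m-1)$-skeleton of $M'$. It therefore induces the zero map on $H_m$
with any local coefficients, and the class vanishes.
\end{proof}

\begin{rem}
The constants $D$, $C$ and $\delta$ come from the compactness arguments
of section~\ref{S:Radial}, and we have no effective bounds for them. We
also do not know whether the field $Z$ in Theorem~\ref{T:manifolds} can
be chosen to be a gradient, as it can in a symmetric space.
\end{rem}

\end{document}
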